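\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rank}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bG}{\mathbf{G}}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}

\begin{document}

\title[Commuting endomorphisms and Hecke eigenspaces]{Commuting endomorphisms of Iwasawa modules and the size of Hecke eigenspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact $p$-adic analytic group with reductive Lie algebra. We prove that the joint cokernel of a family of commuting endomorphisms of a finitely generated projective module over the rational Iwasawa algebra of $G$ is either zero, or has Gelfand--Kirillov dimension at least that of the flag variety. It follows that every non-zero Hecke eigenspace in the completed cohomology of a reductive group which is compact at infinity, in characteristic $0$ or $p$, is at least as large as the heuristics of Calegari and Emerton predict. The group, the prime, the level and the eigenvalues are arbitrary, and Galois representations are not used.
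\end{abstract}

\maketitle

\section{Introduction}

\subsection{Dimensions of Iwasawa modules}
Fix a prime $p$ and a finite extension $K$ of $\Qp$, with ring of integers $\cO$, uniformiser $\varpi$ and residue field $\F$. A compact $p$-adic analytic group $G$ has the completed group algebras
\[\Lambda_G=\cO[[G]],\qquad KG=K\otimes_\cO\Lambda_G,\qquad \Omega_G=\Lambda_G/\varpi\Lambda_G.\]
Finitely generated modules over $KG$ and $\Omega_G$ are dual to admissible Banach representations and admissible smooth mod $p$ representations of $G$, respectively.

Choose a uniform open subgroup $H$ of $G$ and let $\mathfrak{m}$ be the maximal ideal of $\Omega_H$. If $N$ is a non-zero finitely generated $\Omega_G$-module, then the length of $N/\mathfrak{m}^nN$ is a polynomial in $n$ for large $n$. Its degree is the \emph{Gelfand--Kirillov dimension} $\dim N$. For a finitely generated $KG$-module $N$ one sets $\dim N=\dim N^\circ/\varpi N^\circ$, where $N^\circ$ is any finitely generated $\Lambda_G$-submodule spanning $N$. These numbers do not depend on the choices, and they are unchanged when we shrink $G$ or enlarge $K$. When the Lie algebra $\fg$ of $G$ is reductive, we write
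\[\nu=\tfrac12(\dim\fg-\rk\fg)\]
for the dimension of its flag variety.

\subsection{Hecke eigenspaces}\label{Hecke}
Let $\bG$ be a connected reductive group over $\mathbb{Q}$ such that $\bG(\mathbb{R})$ is compact, and let $J$ be a compact open subgroup of $\bG(\mathbb{A}_f^p)$. The \emph{completed cohomology} of tame level $J$ is the space of continuous functions on the profinite set
\[Y=\bG(\mathbb{Q})\backslash \bG(\mathbb{A}_f)/J.\]
It is an admissible representation of $\bG(\Qp)$, and it carries a commuting action of the ring $\mathcal{H}$ of spherical Hecke operators at the unramified primes. A homomorphism $x$ from $\mathcal{H}$ to $K$ or to $\F$ cuts out an eigenspace $\Pi[x]$ in $C(Y,K)$ or in $C(Y,\F)$. These eigenspaces are the candidates for the $p$-adic and mod $p$ local Langlands correspondences. We write $\dim\Pi[x]$ for the dimension of the dual module.

According to the heuristics of Calegari and Emerton (\cite{CE}, \cite[\S 3.1]{Em}), completed cohomology should be spread evenly over a space of eigensystems which has the dimension of a Borel subgroup. Every non-zero $\Pi[x]$ should therefore have dimension exactly $\nu$. This amounts to two questions.
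\begin{itemize}
\item Is $\dim\Pi[x]\geqslant\nu$ whenever $\Pi[x]\neq0$?
\item Is $\dim\Pi[x]\leqslant\nu$?
\end{itemize}

\subsection{Commuting endomorphisms}\label{Main}
We answer the first question by proving a theorem about Iwasawa algebras.

\begin{thm}
Let $G$ be a compact $p$-adic analytic group with reductive Lie algebra.
\begin{enumerate}[{(}a{)}]
\item Let $\mathcal{T}$ be a set of pairwise commuting endomorphisms of a finitely generated projective $KG$-module $M$, and let $N=M/\sum_{t\in\mathcal{T}}tM$. Then $N=0$ or $\dim N\geqslant\nu$.
\item Let $\mathcal{T}$ be a set of pairwise commuting endomorphisms of a finitely generated projective $\Lambda_G$-module $M$, and let $\overline{N}=M/(\varpi M+\sum_{t\in\mathcal{T}}tM)$. Then $\overline{N}=0$ or $\dim\overline{N}\geqslant\nu$.
\end{enumerate}
\end{thm}

The two parts are proved in \S\ref{ProofA} and \S\ref{ProofB}. Taking $M=KG$, we see that a proper left ideal of $KG$ generated by commuting elements has codimension at most $\dim\fg-\nu$, however many generators it needs.

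Lower bounds of this kind are usually obtained by counting equations, as in \cite[Appendix A]{GN}. That requires a bound on the Krull dimension of the commutative ring which acts, and no such bound holds in general. Indeed, by an observation of Abhyankar \cite{Abh}, even $\Lambda_{\Zp^2}$ contains power series rings in arbitrarily many variables.

The closest general result that we know is due to Ardakov and Wadsley \cite[Theorem A]{AW}. For split semisimple $\fg$ and odd very good $p$, they show that a finitely generated $KG$-module is either finite dimensional over $K$, or has dimension at least half that of the minimal nilpotent orbit. Their theorem applies to all modules. For the modules in Theorem \ref{Main}(a), we exclude the finite dimensional alternative, remove the conditions on $p$ and on splitting, and raise the bound from $n-1$ to $n(n-1)/2$ for $\mathfrak{sl}_n$, and from $29$ to $120$ in type $E_8$.

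\subsection{Back to Hecke eigenspaces}\label{Appl}
The following consequence is deduced in \S\ref{ProofC}.

\begin{cor}
Let $\bG$, $p$ and $J$ be as in \S\ref{Hecke}, and let $x$ be a homomorphism from $\mathcal{H}$ to $K$ or to $\F$. If $\Pi[x]\neq0$, then $\dim\Pi[x]\geqslant\nu$.
\end{cor}

To our knowledge, earlier proofs of this inequality for general eigensystems rest on Galois deformation rings, usually by way of Taylor--Wiles patching; see Gee and Newton \cite{GN}. This is how the lower bound enters the equality $\dim\Pi[x]=\nu$ proved for $\GL_2$ over unramified fields and generic mod $p$ eigensystems in \cite{BHHMS} and \cite{HW}. For the quaternion algebra over $\Qp$, see \cite{Pas} and \cite{DPS}. The corollary covers exceptional groups, groups which are not quasi-split at $p$, non-classical eigensystems and residually reducible ones, such as the eigensystem of the constant function.

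The main content lies in characteristic zero. In characteristic $p$ one can also obtain lower bounds by reducing classical forms of growing conductor, as was done for quaternion algebras in \cite{BD} and \cite{Scholze}. Theorem \ref{Main} applies equally to a Shimura variety whenever a Hecke-stable summand of its completed homology is projective.

The equalities just quoted show that the constant $\nu$ cannot be improved in general. Sorgdrager \cite{Sor} has recently proved the bound $\dim\leqslant\nu$, for odd $p$, for admissible Banach representations with an infinitesimal character of $\GL_2$ and of the quaternion units over a $p$-adic field. Whenever his theorem applies to $\Pi[x]$, the corollary turns it into an equality. We prove nothing about the second question of \S\ref{Hecke} here, nor about groups whose completed homology is a torsion module.

\subsection{Ideals and central elements}\label{Ideals}
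The idea of the proof is to perturb the eigenvalues of $\mathcal{T}$. After a suitable completion, the nearby quotients are no larger than $N$. On the other hand, projectivity forces their infinitesimal characters to fill out a ball. It remains to show that some infinitesimal character in this ball admits no small modules.

Suppose that $\fg$ is a non-abelian split reductive Lie algebra over $K$. The centre of $U(\fg)$ is a polynomial ring $Z=K[z_1,\ldots,z_r]$, with generators as in \S\ref{Centre}. For $a\in K^r$, let $\chi_a$ be the character $z_i\mapsto a_i$. By a \emph{ball} we mean a subset $a^0+p^c\Zp^r$ of $K^r$, with $c\geqslant0$.

\begin{thm}
Let $\cL$ be an $\cO$-Lie lattice in $\fg$ and let $\mathcal{B}$ be a ball. There is a constant $\kappa>0$ such that for every integer $k\geqslant2$, some $a\in\mathcal{B}$ has the following property.

Let $E$ be a finite extension of $K$, let $I$ be a two-sided ideal of $U=\cO_E\otimes_\cO U(\cL)$, and let $j\geqslant\kappa k\log k$ be an integer. Suppose that $\chi_a$ sends the central elements of $U$ into $\cO_E$, and sends those which lie in $I$ into $p^j\cO_E$. Then the $\cO_E$-module $U/I$ needs at least $\frac12k^{2\nu}$ generators.
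\end{thm}

This is a quantitative form of the classical fact that every non-zero ideal of $U(\fg)$ meets the centre, and it is proved in \S\ref{ProofIdeals}. We use it as in Joseph's proof of Bernstein's inequality (see \cite[Chapter 8]{KL}): a large algebra cannot act faithfully on a small space. The passage from Iwasawa algebras to affinoid enveloping algebras, and the version of Quillen's Lemma that we need, come from \cite{AW}.

\section{Preliminaries}

\subsection{Affinoid enveloping algebras}\label{Aff}
Let $\cL$ be an $\cO$-Lie algebra, free of finite rank, such that $[\cL,\cL]\subseteq p\cL$. Let $A^\circ$ be the $p$-adic completion of $U(\cL)$. We call $A=K\otimes_\cO A^\circ$ the \emph{affinoid enveloping algebra} of $\cL$. The ring $A^\circ/\varpi A^\circ$ is a commutative polynomial ring over $\F$, so $A^\circ$ and $A$ are Noetherian. We will need three known facts.

\begin{prop}
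\begin{enumerate}[{(}a{)}]
\item Every finitely generated $A$-module has a canonical Banach space topology. Submodules are closed, and $A$-linear maps are continuous.
\item The $p$-adic completion of a Noetherian ring is flat over that ring.
\item Every endomorphism of a simple $A$-module is algebraic over $K$.
\end{enumerate}
\end{prop}
\begin{proof}
See \cite[Proposition 2.1]{ST}, \cite[\S 3.2.3]{Ber} and \cite[Theorem D and \S 8]{AW}, respectively. In the notation of \cite{AW}, $A$ is $\widehat{U(\varpi^{-1}\cL)}_{1,K}$.
\end{proof}

\subsection{The centre}\label{Centre}
Let $\fg$ be a split reductive Lie algebra over $K$. Fix a split Cartan subalgebra $\mathfrak{h}$, with Weyl group $W$, and a set of positive roots. Let $\rho$ and $\rho^\vee$ be the half sums of the positive roots and coroots, and put $\hgt(\mu)=\langle\mu,\rho^\vee\rangle$. The Harish-Chandra isomorphism
\[\gamma:Z\longrightarrow K[\mathfrak{h}^\ast]^W\]
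respects degrees, and $z\in Z$ acts on a module of highest weight $\mu$ by the scalar $\gamma(z)(\mu+\rho)$. We choose $z_1,\ldots,z_r$ so that the $\gamma(z_i)$ are algebraically independent homogeneous generators. Write $U_n$ for the space of elements of degree at most $n$ in $U(\fg)$. Then every element of $Z\cap U_n$ is a polynomial of total degree at most $n$ in the $z_i$. By Kostant's theorem, $U(\fg)$ is a free $Z$-module. All this can be found in \cite[Chapters 7 and 8]{Dix}.

\subsection{Perturbing a complex}\label{Perturb}
The next lemma is a standard stability property from Fredholm theory.

\begin{lem}
Let $X_2\stackrel{d_2}{\longrightarrow}X_1\stackrel{d_1}{\longrightarrow}X_0$ be an exact sequence of $K$-Banach spaces and continuous maps, such that $\im d_1$ is closed and is not all of $X_0$. If $d_1',d_2'$ are sufficiently close to $d_1,d_2$ in operator norm and $d_1'd_2'=0$, then $d_1'$ is not surjective.
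\end{lem}
\begin{proof}
Since $K$ is discretely valued, closed subspaces have closed complements \cite[\S 10]{NFA}. Write $X_1=\ker d_1\oplus C_1$ and $X_0=\im d_1\oplus C_0$, so that $C_0\neq0$. The map $X_2\oplus C_1\to X_1$ given by $d_2$ and the inclusion is surjective, and the map $C_1\oplus C_0\to X_0$ given by $d_1$ and the inclusion is bijective. By the open mapping theorem, both properties survive a small perturbation. The first then gives $\im d_1'=d_1'(C_1)$, and the second gives $d_1'(C_1)\cap C_0=0$.
\end{proof}

\subsection{Polynomials on a ball}\label{Poly}
We normalise the valuation $v$ by $v(p)=1$.

\begin{lem}
Let $\mathcal{B}$ be a ball and let $\mathcal{C}$ be a bounded subset of $K^r$. There is a constant $C$ such that for every $b\in\mathcal{C}$ and every $F\in K[z_1,\ldots,z_r]$ of total degree at most $D$, some $a\in\mathcal{B}$ satisfies $v(F(a))\leqslant v(F(b))+CD$.
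\end{lem}
\begin{proof}
After an affine change of coordinates, $\mathcal{B}=\Zp^r$ and $\mathcal{C}\subseteq p^{-c}\cO^r$ for some $c\geqslant0$. Write $F=\sum_{|\alpha|\leqslant D}c_\alpha\binom{z}{\alpha}$. Since $v(\alpha!)\leqslant|\alpha|$, we have $v\bigl(\binom{b}{\alpha}\bigr)\geqslant-(c+1)D$. So some $c_\alpha$ has valuation at most $v(F(b))+(c+1)D$. Finally, $c_\alpha$ is a $\mathbb{Z}$-linear combination of values of $F$ on $\mathbb{N}^r$.
\end{proof}

\section{Ideals in integral enveloping algebras}

In this section, $\fg$ and $\cL$ are as in Theorem \ref{Ideals}. Implied constants depend only on $\fg$, $\cL$ and the choices made in \S\ref{Centre}, unless we say otherwise.

\subsection{Projection onto the centre}\label{Proj}
The adjoint action on $U(\fg)$ is semisimple, so $U(\fg)=Z\oplus[\fg,U(\fg)]$. Let $u\mapsto u^\natural$ be the projection onto $Z$. We need to control its denominators.

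\begin{lem}
There is an integer $c_1\geqslant0$ with the following property. If $E$ is a finite extension of $K$, $I$ is a two-sided ideal of $\cO_E\otimes_\cO U(\cL)$, and $u\in I$ has degree at most $n$, then $p^{c_1n}u^\natural\in I$.
\end{lem}
\begin{proof}
We may assume that $n\geqslant1$. By the Harish-Chandra isomorphism, there is a polynomial $\zeta(T)\in Z[T]$ which acts on each module of highest weight $\mu$ by
\[\prod_{w\in W}\bigl(T-\hgt(w(\mu+\rho)-\rho)\bigr).\]
Let $\eta$ be the largest height of a root. The highest weight $\mu$ of a non-trivial simple submodule of $U_n$ is a non-zero dominant element of the root lattice, and so $\hgt(\mu)\in\{1,\ldots,\eta n\}$. Looking at the factor with $w=1$, we see that
\[\xi=\zeta(1)\zeta(2)\cdots\zeta(\eta n)\]
kills every such submodule under the adjoint action.

The numbers $n_w=\hgt(\rho-w\rho)$ are non-negative integers, and $\xi$ acts on the trivial module by the positive integer
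\[q=\prod_{w\in W}\frac{(\eta n+n_w)!}{n_w!},\]
which has valuation $O(n)$. Hence $q^{-1}\xi$ acts on $U_n$ as $u\mapsto u^\natural$. The coefficients of $\zeta$ lie in $p^{-c}U(\cL)$ for some fixed $c$, so $p^{c_1n}q^{-1}\xi\in U(\cL)$ for a suitable $c_1$. The adjoint action of $U(\cL)$ preserves $I$.
\end{proof}

\subsection{A Gram determinant}\label{Gram}
Let $k\geqslant2$ and let $V$ be the simple module of highest weight $k\rho$, with central character $\chi_V$. By Weyl's formula, $\End_K(V)$ has dimension $R=(k+1)^{2\nu}$. Put $\ell=k\hgt(2\rho)$ and $m=3\ell$.

\begin{prop}
There are elements $u_1,\ldots,u_R\in U(\cL)\cap U_m$ such that
\[\Delta=\det\bigl(p^{2c_1m}(u_iu_l)^\natural\bigr)_{i,l}\in Z\]
satisfies $v(\chi_V(\Delta))\leqslant O(Rk\log k)$.
\end{prop}
\begin{proof}
Every weight of $V$ has the form $k\rho-\beta$ with $0\leqslant\hgt(\beta)\leqslant\ell$. So the projection of $V$ onto its highest weight line is a polynomial of degree at most $\ell$ in $\rho^\vee$. Moreover, $V$ is spanned by the images of a highest weight vector under products of at most $\ell$ negative root vectors. Dually, $V^\ast$ is spanned by the composites of the highest weight functional with products of at most $\ell$ positive root vectors. It follows that $\End_K(V)$ is spanned by the monomials of degree at most $m$ in a Chevalley basis of $[\fg,\fg]$.

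Choose such monomials $u_1',\ldots,u_R'$ which form a basis of $\End_K(V)$, and let
\[\delta=\det\bigl(\tr_V(u_i'u_l')\bigr)_{i,l}.\]
The trace form is non-degenerate and the Chevalley basis preserves a $\mathbb{Z}$-form of $V$, so $\delta$ is a non-zero integer. The complex form of $V$ embeds in the $k$-th tensor power of the module of highest weight $\rho$. For the resulting Hermitian norm, each element of the Chevalley basis acts with operator norm $O(k)$. Hence every trace above has archimedean absolute value at most $\exp(O(k\log k))$. Therefore $\log|\delta|=O(Rk\log k)$, and consequently $v(\delta)=O(Rk\log k)$.

Choose $c_2\geqslant0$ such that $p^{c_2}$ multiplies the Chevalley basis into $\cL$, and put $u_i=p^{c_2m}u_i'$. Since $\tr_V$ vanishes on $[\fg,U(\fg)]$, we have $\chi_V(u^\natural)=\tr_V(u)/\dim_KV$ for all $u$. Thus
\[v(\chi_V(\Delta))\leqslant v(\delta)+2(c_1+c_2)mR,\]
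and $m=O(k)$.
\end{proof}

\subsection{Proof of Theorem \ref{Ideals}}\label{ProofIdeals}
Keep the notation of \S\ref{Gram}. The element $\Delta$ lies in $Z\cap U_{2mR}$, so it is a polynomial of degree $O(Rk)$ in $z_1,\ldots,z_r$. The numbers $\chi_V(z_i)=\gamma(z_i)((k+1)\rho)$ are values of fixed polynomials at integers, so they stay in a bounded subset of $K$ as $k$ varies. By Lemma \ref{Poly} and Proposition \ref{Gram}, there is a point $a\in\mathcal{B}$ such that
\begin{equation}\label{Upper}
v(\chi_a(\Delta))\leqslant\tfrac12\kappa Rk\log k,
\end{equation}
where $\kappa>0$ depends on $\mathcal{B}$ but not on $k$.

Let $E$, $I$ and $j$ be as in the statement, and suppose that $U/I$ is generated by $n<R/2$ elements. Since $\cO_E$ is a discrete valuation ring, the image of the map
\[\cO_E^R\longrightarrow U/I,\qquad(\lambda_i)\longmapsto\sum_i\lambda_iu_i\]
is also generated by $n$ elements. So $\cO_E^R$ has a basis of which at least $R-n$ members lie in the kernel. If $(\lambda_i)$ is in the kernel, then $\sum_i\lambda_iu_iu_l\in I$ for each $l$, and Lemma \ref{Proj} gives
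\[\sum_i\lambda_i\,\chi_a\bigl(p^{2c_1m}(u_iu_l)^\natural\bigr)\in p^j\cO_E.\]
The same lemma, applied to the unit ideal, shows that the matrix with entries $\chi_a(p^{2c_1m}(u_iu_l)^\natural)$ is integral. We have just seen that after multiplying it by an element of $\GL_R(\cO_E)$, at least $R-n$ of its rows become divisible by $p^j$. Hence
\[v(\chi_a(\Delta))\geqslant(R-n)j>\tfrac12\kappa Rk\log k,\]
contradicting \eqref{Upper}. So $U/I$ needs at least $R/2\geqslant\frac12k^{2\nu}$ generators. \qed

\section{Quotients by commuting endomorphisms}

\subsection{Two affinoid algebras}\label{Two}
Until the end of \S\ref{ProofA}, $M$ and $N$ are as in Theorem \ref{Main}(a). We may assume that
\begin{itemize}
\item $N\neq0$, and we put $e=\dim N$;
\item $\fg$ is not abelian, and $\fg_K=K\otimes\fg$ is split;
\item $\mathcal{T}=\{t_1,\ldots,t_s\}$ is finite, because $M$ is Noetherian.
\end{itemize}
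Let $L=p^nL_H$, where $L_H$ is the Lie lattice of a uniform open subgroup $H$ and $n\geqslant0$. Let $A$ and $A_1\subseteq A$ be the affinoid enveloping algebras of $\cO\otimes L$ and of $\cL=\cO\otimes pL$. We replace $G$ by its uniform open subgroup $\exp(p^3L)$; the module $M$ remains finitely generated and projective.

For $x\in pL$, the series $\exp(p^2x)$ converges in $A_1^\circ$, and
\begin{equation}\label{Exp}
\exp(p^2x)\equiv1+p^2x\pmod{p^3A_1^\circ}.
\end{equation}
By the Campbell--Hausdorff formula, we obtain a ring homomorphism $\Lambda_G\to A_1^\circ$. It sends the augmentation ideal $I_G$ into $p^2A_1^\circ$.

\begin{lem}
We can choose $L$ so that $A\otimes_{KG}N\neq0$.
\end{lem}
\begin{proof}
Let $N^\ast$ be the admissible Banach representation dual to $N$, regarded as a right module. Its locally analytic vectors are dense \cite[Theorem 7.1]{ST}. So for some uniform open subgroup $H$, the space $D$ of vectors whose orbit maps are rigid analytic on $H$ is non-zero. This is a Banach space which embeds continuously in $N^\ast$, and $\fg$ acts on it by bounded operators. Choose $n$ so that $L=p^nL_H$ acts by operators of norm at most $1$. Then $D$ is a right $A$-module, and by Taylor's formula the resulting action of $KG$ is the given one. The evaluation map
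\[D\otimes_A(A\otimes_{KG}N)=D\otimes_{KG}N\longrightarrow K\]
is non-zero.
\end{proof}

\subsection{A small spanning set}\label{Span}
Fix such an $L$, a basis $x_1,\ldots,x_d$ of $pL$, and generators $\epsilon_1,\ldots,\epsilon_g$ of $M$. Let
\[M_1^\circ\subseteq A_1\otimes_{KG}M\qquad\text{and}\qquad N_1^\circ\subseteq A_1\otimes_{KG}N\]
be the $A_1^\circ$-submodules generated by the images of the $\epsilon_i$. For $\sigma=(\alpha,i)$ in $\mathbb{N}^d\times\{1,\ldots,g\}$, put $|\sigma|=|\alpha|$ and $w_\sigma=x^\alpha\epsilon_i\in M_1^\circ$.

Let $f(n)$ be the dimension of the subspace of $N_1^\circ/\varpi N_1^\circ$ spanned by the images of the $w_\sigma$ with $|\sigma|\leqslant n$. Choose a set $\Sigma$ of indices such that for every $n$, the $w_\sigma$ with $\sigma\in\Sigma$ and $|\sigma|\leqslant n$ give a basis of this subspace.

\begin{lem}
We have $f(n)=O(n^e)$.
\end{lem}
\begin{proof}
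Let $N^\circ$ be the $\Lambda_G$-submodule of $N$ generated by the images of the $\epsilon_i$, and let $Q$ be the image of $N^\circ$ in $N_1^\circ/p^{2n+1}N_1^\circ$. Then $Q$ is a quotient of $N^\circ/I_G^{n+1}N^\circ$. By Nakayama's Lemma and the definition of $e$, it is generated by $O(n^e)$ elements over $\cO$.

Put $b_i=\exp(p^2x_i)-1\in\Lambda_G$. For $\sigma=(\alpha,i)$, formula \eqref{Exp} shows that the image of $b^\alpha\epsilon_i$ in $N_1^\circ$ is $p^{2|\sigma|}$ times an element congruent to $w_\sigma$ modulo $p$. Now let $\sigma$ run over the members of $\Sigma$ with $|\sigma|\leqslant n$. Since $N_1^\circ$ is torsionfree over $\cO$ and these $w_\sigma$ are linearly independent modulo $\varpi$, the elements $b^\alpha\epsilon_i$ generate a submodule of $Q$ isomorphic to $\bigoplus_\sigma\cO/p^{2n+1-2|\sigma|}\cO$. This submodule needs $f(n)$ generators, and over a discrete valuation ring a submodule needs no more generators than the whole module.
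\end{proof}

The kernel $M_0^\circ$ of $M_1^\circ\to N_1^\circ$ is finitely generated over $A_1^\circ$, and it is contained in $\sum_it_i(A_1\otimes_{KG}M)$. Dividing each $t_i$ by a large power of $p$ changes neither $N$ nor any of the objects just defined. So we may assume from now on that
\begin{equation}\label{Scale}
M_0^\circ\subseteq p\sum_{i=1}^st_iM_1^\circ .
\end{equation}

\subsection{Perturbing the eigenvalues}\label{Nbhd}
Let $\cM=A\otimes_{KG}M$. Because the $t_i$ commute, $\cM$ is a module over the polynomial ring $A[y_1,\ldots,y_s]$, with $y_i$ acting as $t_i$. Let $B^\circ$ be the $p$-adic completion of $A^\circ[y_1,\ldots,y_s]$, let $B=K\otimes_\cO B^\circ$, and define
\[X=B\otimes_{A[y_1,\ldots,y_s]}\cM.\]
Thus $X$ is the restriction of $\cM$ to the polydisc $|t_i|\leqslant1$. It is generated over $B$ by the images of the $\epsilon_i$. The ring $B$ is the affinoid enveloping algebra of the direct sum of $\cO\otimes L$ and an abelian Lie algebra of rank $s$, so Proposition \ref{Aff} applies to it. The $y_i$ are central in $B$, and so is the centre $Z=K[z_1,\ldots,z_r]$ of $U(\fg_K)$. For $a\in K^r$, put
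\[X_a=X\Big/\sum_{i=1}^r(z_i-a_i)X.\]

\begin{prop}
After a finite extension of $K$, there is a ball $\mathcal{B}$ such that $X_a\neq0$ for all $a\in\mathcal{B}$.
\end{prop}
\begin{proof}
We have $X/\sum_iy_iX\cong A\otimes_{KG}N$, so $X\neq0$ by Lemma \ref{Two}. Hence $X$ has a simple quotient. By Proposition \ref{Aff}(c), $Z$ acts on this quotient through a finite field extension of $K$. All our constructions commute with finite extensions of $K$, and these preserve $f$, $\Sigma$ and \eqref{Scale}. So we may assume that $X_{a^0}\neq0$ for some $a^0\in K^r$.

The module $\cM$ is projective over $A$, the ring $A$ is flat over $U(\fg_K)$ by Proposition \ref{Aff}(b), and $U(\fg_K)$ is free over $Z$. So $\cM$ is flat over $Z$. The Koszul complex of $\cM$ with respect to $z_1-a_1,\ldots,z_r-a_r$ is therefore exact in positive degrees, for every $a\in K^r$. It is a complex of $A[y_1,\ldots,y_s]$-modules, and $B$ is flat over this ring, again by Proposition \ref{Aff}(b). Tensoring with $B$ gives an exact sequence
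\[X^{\binom r2}\xrightarrow{\ d_2(a)\ }X^r\xrightarrow{\ d_1(a)\ }X\longrightarrow X_a\longrightarrow0.\]
By Proposition \ref{Aff}(a), the terms are Banach spaces, the maps are continuous and the image of $d_1(a^0)$ is closed. The operators $d_i(a)-d_i(a^0)$ are given by scalar matrices which tend to zero as $a\to a^0$. Now apply Lemma \ref{Perturb}.
\end{proof}

\subsection{Simple quotients are small}\label{Small}
The point of the next result is that the function $f$ does not depend on $a$.

\begin{prop}
Suppose that $X_a\neq0$, and let $j\geqslant1$. Then there are a finite extension $E$ of $K$ and a two-sided ideal $I$ of $U=\cO_E\otimes_\cO U(\cL)$ such that
\begin{enumerate}[{(}a{)}]
\item $U/I$ is generated by at most $f(j)^2$ elements over $\cO_E$;
\item $\chi_a$ sends the central elements of $U$ into $\cO_E$, and sends those which lie in $I$ into $p^j\cO_E$.
\end{enumerate}
\end{prop}
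\begin{proof}
Let $S$ be a simple quotient of the $B$-module $X_a$, and let $S_0$ be the $B^\circ$-submodule of $S$ generated by the images $\overline{\epsilon}_i$ of the $\epsilon_i$. By Proposition \ref{Aff}(c), the $y_i$ generate a finite field extension $E$ of $K$ inside $\End_B(S)$. They lie in $\cO_E$. Indeed, if $y_i\notin\cO_E$ then $\varpi$ is invertible in $\cO[y_i]$, so $\varpi S_0=S_0$, contrary to Nakayama's Lemma.

Put $S^\circ=\cO_ES_0$. This is again a non-zero finitely generated $B^\circ$-module, so $\varpi_ES^\circ\neq S^\circ$ for a uniformiser $\varpi_E$ of $E$. Hence one of the generators $\overline{\epsilon}_i$, which we call $\overline{\epsilon}$, lies outside $\varpi_ES^\circ$.

The natural map $A_1\otimes_{KG}M\to\cM\to X\to S$ is $A_1$-linear, and it intertwines $t_i$ with $y_i$. Let $P\subseteq S^\circ$ be the $\cO_E$-span of the image of $M_1^\circ$; this is a $U$-module. Let $P'\subseteq P$ be the $\cO_E$-span of the images of the $w_\sigma$ with $\sigma\in\Sigma$. By the choice of $\Sigma$,
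\[M_1^\circ=\sum_{\sigma\in\Sigma}\cO w_\sigma+M_0^\circ+pM_1^\circ.\]
Since $y_i\in\cO_E$, formula \eqref{Scale} shows that $M_0^\circ$ maps into $pP$. So $P=P'+pP$, and by iteration $P=P'+p^jP$. Each $x_i$ lies in $pA^\circ$, so $w_\sigma$ maps into $p^{|\sigma|}S^\circ$. It follows that the $U$-module
\[\overline{P}=(P+p^jS^\circ)/p^jS^\circ\]
is generated over $\cO_E$ by the $w_\sigma$ with $\sigma\in\Sigma$ and $|\sigma|<j$. There are at most $f(j)$ of these.

Let $I$ be the annihilator of $\overline{P}$ in $U$. Then $U/I$ embeds in $\End_{\cO_E}(\overline{P})$, which is a direct sum of at most $f(j)^2$ cyclic $\cO_E$-modules. This proves (a).

A central element $z$ of $U$ acts on $S$ by the scalar $\chi_a(z)\in E$. So $\chi_a(z)\overline{\epsilon}$ lies in $S^\circ$, and it lies in $p^jS^\circ$ when $z\in I$. As $\overline{\epsilon}\notin\varpi_ES^\circ$, this proves (b).
\end{proof}

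The results announced in the introduction now follow quickly.

\subsection{Proof of Theorem \ref{Main}(a)}\label{ProofA}
Let $\mathcal{B}$ be the ball given by Proposition \ref{Nbhd}, and apply Theorem \ref{Ideals} to $\fg_K$, $\cL$ and $\mathcal{B}$. For each $k\geqslant2$ we obtain a point $a\in\mathcal{B}$, and $X_a\neq0$. Take $j=\lceil\kappa k\log k\rceil$ in Proposition \ref{Small}. The resulting ideal satisfies the hypotheses of Theorem \ref{Ideals}, so Lemma \ref{Span} gives
\[\tfrac12k^{2\nu}\leqslant f(j)^2=O\bigl((k\log k)^{2e}\bigr),\]
with an implied constant independent of $k$. Letting $k\to\infty$, we find that $e\geqslant\nu$. \qed

\subsection{Proof of Theorem \ref{Main}(b)}\label{ProofB}
We may assume that $G$ is uniform, that $\overline{N}\neq0$, and that $\mathcal{T}=\{t_1,\ldots,t_s\}$. The $\cO$-module $F=M/I_GM$ is free of finite rank. Let $T$ be the commutative $\cO$-subalgebra of $\End_\cO(F)$ generated by the $t_i$, and let $\mathfrak{n}=(\varpi,t_1,\ldots,t_s)\subseteq T$. Then $F/\mathfrak{n}F=\overline{N}/I_G\overline{N}$ is non-zero by Nakayama's Lemma. So $\mathfrak{n}$ is a maximal ideal, and $F_\mathfrak{n}$ is a non-zero direct summand of $F$ on which each $t_i$ is topologically nilpotent.

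After enlarging $K$, the space $K\otimes F_\mathfrak{n}$ has a one-dimensional quotient on which each $t_i$ acts by a scalar $\lambda_i\in\varpi\cO$. Hence
\[N=(K\otimes M)\Big/\sum_{i=1}^s(t_i-\lambda_i)(K\otimes M)\]
is non-zero, and $\dim N\geqslant\nu$ by part (a). Let $N^\circ$ be the image of $M$ in $N$. Then $N^\circ/\varpi N^\circ$ is a quotient of $\overline{N}$, so $\dim\overline{N}\geqslant\dim N\geqslant\nu$. \qed

\subsection{Proof of Corollary \ref{Appl}}\label{ProofC}
Let $G$ be a uniform open subgroup of $\bG(\Qp)$. Since $\bG(\mathbb{R})$ is compact, $\bG(\mathbb{Q})$ is discrete and cocompact in $\bG(\mathbb{A}_f)$. So $G$ acts on $Y$ with finitely many orbits and finite stabilisers. The stabilisers are trivial because $G$ is torsionfree. The $\cO$-linear dual $M$ of $C(Y,\cO)$ is therefore a free $\Lambda_G$-module of finite rank, on which the commutative ring $\mathcal{H}$ acts by endomorphisms.

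If $x$ takes values in $K$, then the dual of $\Pi[x]$ is the quotient of $K\otimes M$ by the images of the operators $h-x(h)$ with $h\in\mathcal{H}$, and Theorem \ref{Main}(a) applies. If $x$ takes values in $\F$, choose a lift $\widetilde{x}(h)\in\cO$ of each $x(h)$, and apply Theorem \ref{Main}(b) to the operators $h-\widetilde{x}(h)$. \qed

\begin{thebibliography}{99}

\bibitem{Abh} S. Abhyankar, \emph{Two notes on formal power series}, Proc. Amer. Math. Soc. \textbf{7} (1956).

\bibitem{AW} K. Ardakov and S. Wadsley, \emph{On irreducible representations of compact $p$-adic analytic groups}, Ann. of Math. (2) \textbf{178} (2013).

\bibitem{Ber} P. Berthelot, \emph{$\mathcal{D}$-modules arithm\'etiques I. Op\'erateurs diff\'erentiels de niveau fini}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{29} (1996).

\bibitem{BD} C. Breuil and F. Diamond, \emph{Formes modulaires de Hilbert modulo $p$ et valeurs d'extensions entre caract\`eres galoisiens}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{47} (2014).

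\bibitem{BHHMS} C. Breuil, F. Herzig, Y. Hu, S. Morra and B. Schraen, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for $\GL_2$}, Invent. Math. \textbf{234} (2023).

\bibitem{CE} F. Calegari and M. Emerton, \emph{Completed cohomology---a survey}, in: Non-abelian fundamental groups and Iwasawa theory, London Math. Soc. Lecture Note Ser. \textbf{393}, Cambridge Univ. Press, 2012.

\bibitem{Dix} J. Dixmier, \emph{Enveloping algebras}, Grad. Stud. Math. \textbf{11}, Amer. Math. Soc., 1996.

\bibitem{DPS} G. Dospinescu, V. Pa\v{s}k\=unas and B. Schraen, \emph{Gelfand--Kirillov dimension and the $p$-adic Jacquet--Langlands correspondence}, J. Reine Angew. Math. \textbf{801} (2023).

\bibitem{Em} M. Emerton, \emph{Completed cohomology and the $p$-adic Langlands program}, Proceedings of the International Congress of Mathematicians (Seoul, 2014), Vol. II.

\bibitem{GN} T. Gee and J. Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu \textbf{21} (2022).

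\bibitem{HW} Y. Hu and H. Wang, \emph{On the mod $p$ cohomology for $\GL_2$: the non-semisimple case}, Camb. J. Math. \textbf{10} (2022).

\bibitem{KL} G. R. Krause and T. H. Lenagan, \emph{Growth of algebras and Gelfand--Kirillov dimension}, revised edition, Grad. Stud. Math. \textbf{22}, Amer. Math. Soc., 2000.

\bibitem{Pas} V. Pa\v{s}k\=unas, \emph{On some consequences of a theorem of J. Ludwig}, J. Inst. Math. Jussieu \textbf{21} (2022).

\bibitem{NFA} P. Schneider, \emph{Nonarchimedean functional analysis}, Springer, 2002.

\bibitem{ST} P. Schneider and J. Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. \textbf{153} (2003).

\bibitem{Scholze} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{51} (2018).

\bibitem{Sor} R. Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units}, preprint (2026), arXiv:2602.08856.

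\end{thebibliography}

\end{document}
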